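# The moduli space of stable curves of genus at least four is not a Mori dream space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cox ring of $\overline M_g$ is not finitely generated for any $g\ge4$, in any characteristic. Over $\mathbb C$, the big divisor $N\lambda-\delta_2$ has a non-finitely generated section ring for all large $N$. The bound on the genus is sharp: over $\mathbb C$, $\overline M_g$ is a Mori dream space if and only if $g\le3$.

## 1. Introduction

A normal projective $\mathbb Q$-factorial variety with $\operatorname{Pic}_{\mathbb Q}=N^1_{\mathbb Q}$ is a *Mori dream space* if its Cox ring is finitely generated [HK]. Which moduli spaces of stable curves have this property is a long-standing question; see [HK] and [FS, Table 3].

### Previous results

In characteristic zero, $\overline M_{g,n}$ is known not to be a Mori dream space in the following cases.

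* $g\ge3$ and $n\ge1$, by Keel [Ke], who found a nef divisor that is not semiample. Choi [Ch] found many more such divisors.
* $g\ge2$ and $n\ge2$, by Mullane [Mu], who showed that the pseudoeffective cone is not polyhedral.
* $g=1$ and $n\ge3$, by Chen and Coskun [CC].
* $g=0$ and $n\ge7$, by Braun [Br]. This completes work of Castravet–Tevelev [CT], González–Karu, Hausen–Keicher–Laface and Mullane.

All of these results need marked points. The Mori dream property passes from a variety to its images [Ok], so its failure for $\overline M_{g,n}$ says nothing about $\overline M_g$. To my knowledge, the question for $\overline M_g$ was open for every $g\ge4$.

### New results

Let $\lambda,\delta_0,\delta_1,\dots$ be the usual line bundles on the stack $\overline{\mathcal M}_g$. Put
$$R_{a,m}=H^0(\overline{\mathcal M}_g,\;a\lambda-m\delta_2),\qquad R=\bigoplus_{a,m\ge0}R_{a,m}.$$

**Theorem A.** *Let $g\ge4$. Over any algebraically closed field, $R$ is not finitely generated, and $\overline M_g$ is not a Mori dream space.*

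**Theorem B.** *Let $g\ge4$. Over $\mathbb C$, for every sufficiently large integer $N$, the divisor $N\lambda-\delta_2$ is big and its section ring is not finitely generated.*

**Theorem C.** *Let $g\ge2$. Over $\mathbb C$, $\overline M_g$ is a Mori dream space if and only if $g\le3$.*

Theorem C requires finite generation in genus three. The cones and birational models of $\overline M_3$ were studied by Faber [Fa], Rulla [Ru] and Hyeon–Lee [HL], and I claim no novelty for the cone computations in that genus. Section 6 gives a full proof of finite generation.

### The method

Keel and McKernan [KM, 4.5 and 4.8] constrain the effective divisors on $\overline M_{0,n}/S_n$ by restricting them to fibres of forgetful maps that move inside the boundary. The conormal bundle of a boundary divisor is a product of cotangent lines, so this gives explicit linear inequalities.

We make a similar restriction on the codimension two stratum of curves with two elliptic tails. Instead of restricting a section, we restrict its leading Taylor coefficient along the stratum. The two tails then contribute independent cotangent classes, although both belong to the same boundary divisor.

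The resulting inequality is strict, because equality would force a non-torsion line bundle to be trivial. It is also asymptotically sharp, by an ampleness computation on one fibre of the Torelli map. These two facts are incompatible with finite generation.

The use of non-torsion bundles of degree zero goes back to Zariski. The behaviour of $C\times C$ near a fibre class, in Lemma 1 below, also underlies the non-polyhedrality results of Rabindranath [Ra] and Mullane [Mu].

### Conventions

We identify the rational Picard groups of the stack and the coarse space. For divisors $L_1,\dots,L_r$ on a normal projective variety, write
$$R(L_1,\dots,L_r)=\bigoplus_{n_i\ge0}H^0\Big(\sum n_iL_i\Big).$$
We use three standard facts [HK, ADHL].

* On a Mori dream space, every such ring is finitely generated.
* Such a ring is finitely generated if all the $L_i$ are semiample.
* Finite generation of a ring of sections graded by a finitely generated monoid is equivalent to that of a Veronese subring of finite index.

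Formulas for pulling back tautological classes by gluing maps can be found in [ACG].

## 2. Divisors on the square of a curve

In Sections 2–5 we fix $g\ge4$ and put
$$h=g-2\ge2,\qquad \nu=2h-1.$$
Let $C$ be a smooth projective curve of genus $h$. On $C\times C$, let $\Delta$ be the diagonal and let $K_1,K_2$ be the two pullbacks of $K_C$. For integers $i,j,m$ put
$$L(i,j,m)=i(K_1+\Delta)+j(K_2+\Delta)-m\Delta .$$

**Lemma 1.**

(a) *If $L(i,j,m)$ has a nonzero section, then $i+\nu j\ge m$. The inequality is strict if $j>0$.*

(b) *If $b,c$ are positive integers with $c<\nu b$, then $L(N,b,N+c)$ is ample for $N\gg0$.*

*Proof.* (a) For all but finitely many $x\in C$, the section is nonzero on $\{x\}\times C$. There the line bundle is $jK_C+(i+j-m)x$, of degree $i+\nu j-m$. So this number is nonnegative.

Suppose it is zero and $j>0$. Then $jK_C\sim j(2h-2)x$ for all but finitely many $x$. Fix one such point $x_0$. Infinitely many distinct points $x-x_0$ of the Jacobian are then killed by $j(2h-2)$. This is impossible in any characteristic.

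(b) We have $L(N,b,N+c)=NK_1+\big(bK_2+(b-c)\Delta\big)$. The second summand has degree $\nu b-c>0$ on the fibres of the first projection, so it is relatively ample. The class $K_1$ is the pullback of an ample class on the base. ∎

## 3. A Torelli fibre and a family of valuations

### 3.1 Level structures

Fix a prime $\ell\ge3$ different from the characteristic, and put $\Gamma=\operatorname{Sp}_{2g}(\mathbb Z/\ell)$. Let $M$ be the moduli space of genus $g$ stable curves of compact type with symplectic level $\ell$ structure. Let $A$ be the corresponding moduli space of principally polarized abelian varieties.

Both are smooth quasi-projective varieties. The map $M\to\mathcal M_g^{ct}$ is an étale $\Gamma$-torsor, and the Torelli map $t:M\to A$ is projective [DM, FC].

A node of a curve of compact type splits its Jacobian into two factors. It therefore determines an unordered orthogonal splitting of $(\mathbb Z/\ell)^{2g}$. This splitting is locally constant in families in which the node persists. Distinct nodes of one curve give distinct splittings, because by stability they partition the components of positive genus differently.

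Hence the boundary of $M$ is a union of smooth divisors with normal crossings, indexed by splittings. The pullback of $\delta_2$ is the sum of those indexed by splittings of ranks $\{4,2g-4\}$, each with multiplicity one.

Fix a smooth curve $C$ of genus $h$ and non-isomorphic elliptic curves $E_1,E_2$. Let $o\in A$ be the point given by
$$J=J(C)\times E_1\times E_2$$
with some level structure, and put $F=t^{-1}(o)$. Let $D_0,D_1,D_2\subset M$ be the boundary divisors whose splittings separate off $J(C)$, $E_1$ and $E_2$ respectively. Then $D_0$ occurs in $\delta_2$. Since $g\ge4$, the divisors $D_1$ and $D_2$ do not.

### 3.2 The fibre $F$

The decomposition of a principally polarized abelian variety into indecomposable factors is unique. By Torelli's theorem, a curve in $F$ therefore has exactly three components of positive genus, isomorphic to $C$, $E_1$ and $E_2$. By stability, either they form a chain, or they are all attached to one rational component. In particular, $D_0,D_1,D_2$ are the only boundary divisors meeting $F$.

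All these curves occur in the following three families. Elliptic tails are attached at their origins, and a rational component is inserted when two marked points collide.

* Over $Y_0=C\times C$: attach $E_1$ and $E_2$ to the two marked points of $(C;x,y)$.
* Over $Y_1=C\times E_1$: attach $(C,x)$ and $E_2$ to the two marked points of $(E_1;0,y)$.
* Over $Y_2=C\times E_2$: do the same with $E_1$ and $E_2$ exchanged.

Each family has constant Jacobian $J$, so it lifts to $M$ once a level structure on $J$ is chosen. The finitely many lifts that land in $F$ cover $F$. Automorphisms of the polarized variety $J$ preserve its three factors. So on each such lift, $D_0,D_1,D_2$ correspond to the nodes cutting off $C,E_1,E_2$.

**Lemma 2.** *The pullbacks of $\mathcal O_M(-iD_1-jD_2-mD_0)$ to $Y_0,Y_1,Y_2$ are respectively*
$$L(i,j,m),\qquad \omega_C^{m}\boxtimes\mathcal O_{E_1}\big((m+j-i)[0]\big),\qquad \omega_C^{m}\boxtimes\mathcal O_{E_2}\big((m+i-j)[0]\big).$$

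*Proof.* The conormal bundle of a boundary divisor is the tensor product of the two cotangent lines at the node.

On $Y_0$, the cotangent lines at the two marked points are $K_1+\Delta$ and $K_2+\Delta$, and the tails are constant. So these are the pullbacks of $-D_1$ and $-D_2$. The divisor $D_0$ pulls back to the collision divisor $\Delta$.

For the family $(E_1;0,y)$, both cotangent lines and the collision divisor have class $[0]$. So on $Y_1$, the classes $-D_0$, $-D_2$ and $D_1$ pull back to $K_C+[0]$, $[0]$ and $[0]$. The case of $Y_2$ is symmetric. ∎

### 3.3 Valuations

Fix a lift of $Y_0$ to $F$. Let $\Sigma$ be the connected component of the smooth scheme $D_1\cap D_2$ that contains it, and let $\eta$ be the generic point of $\Sigma$. Write $z_1,z_2$ for local equations of $D_1,D_2$.

For real $\mu>0$, let $v_\mu$ be the monomial valuation at $\eta$ with $v_\mu(z_1)=1$ and $v_\mu(z_2)=\mu$. Explicitly, expand $f=\sum c_{ij}z_1^iz_2^j$ in $\widehat{\mathcal O}_{M,\eta}\cong k(\Sigma)[[z_1,z_2]]$. Then
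$$v_\mu(f)=\min\{\,i+\mu j: c_{ij}\ne0\,\}.$$
Only the exponents that are minimal for the product order on $\mathbb N^2$ matter, and there are finitely many of them. So for fixed $f\neq0$, the function $\mu\mapsto v_\mu(f)$ is a minimum of finitely many nondecreasing affine functions. We define $v_\mu$ on sections of a line bundle by trivializing the bundle at $\eta$.

Suppose that $\mu$ is irrational. Near $\Sigma$, let $\mathcal I_{\ge\rho}$ and $\mathcal I_{>\rho}$ be the ideal sheaves generated by the monomials $z_1^iz_2^j$ with $i+\mu j\ge\rho$ and $i+\mu j>\rho$ respectively. A weight $\rho=i+\mu j$ determines $(i,j)$, and
$$\mathcal I_{\ge\rho}/\mathcal I_{>\rho}\cong\mathcal O(-iD_1-jD_2)|_\Sigma .$$
These quotients are torsion-free on $\Sigma$, and only finitely many weights lie below any bound. Induction on the weight gives the following statement.

**(∗)** *Let $\mu$ be irrational, and let $s$ be a regular section of a line bundle $\mathcal L$ on an open set containing $\eta$, with $v_\mu(s)=\rho=i+\mu j$. Then $s$ lies in $\mathcal I_{\ge\rho}\mathcal L$ at every point of $\Sigma$ in that open set. Its leading coefficient is a nonzero regular section of $\mathcal L(-iD_1-jD_2)|_\Sigma$ there.*

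### 3.4 From local functions to global sections

The Torelli map extends to a morphism from $\overline{\mathcal M}_g$ to the minimal compactification $A_g^*$. The preimage of $A_g$ is $\mathcal M_g^{ct}$, and a multiple of $\lambda$ is the pullback of an ample line bundle [FC, Chapter V].

Choose a section of a power of this ample bundle that vanishes on $A_g^*\setminus A_g$ but not at $J$. Let $\phi\in R_{e,0}$ be its pullback, where $e>0$. Let $V\subset A$ be its nonvanishing locus, and put $U=t^{-1}(V)$. Then $V$ is a $\Gamma$-invariant affine neighbourhood of $o$, and
$$[U/\Gamma]=\{\phi\ne0\}\subset\overline{\mathcal M}_g,\qquad v_\mu(\phi)=0.$$

**Lemma 3.** *Let $\mu>0$, $m>0$ and $0\ne f\in H^0(U,\mathcal O(-m\delta_2))$. Then there are $a\ge0$, $m'>0$ and $0\neq s\in R_{a,m'}$ with*
$$v_\mu(s)/m'\le v_\mu(f)/m .$$

*Proof.* Regard $f$ as a function on $U$, and write
$$\prod_{\gamma\in\Gamma}(T-\gamma f)=T^d+c_1T^{d-1}+\dots+c_d .$$
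Since $f$ is a root, some nonzero $c_i$ satisfies $v_\mu(c_i)\le i\,v_\mu(f)$. Otherwise $f^d$ would be the unique term of least value in a sum equal to zero.

The function $c_i$ is $\Gamma$-invariant and vanishes to order at least $im$ along $\delta_2$. It is therefore a section of $\mathcal O(-im\delta_2)$ over $\{\phi\ne0\}$. For $r\gg0$, the product $s=\phi^rc_i$ extends to an element of $R_{re,\,im}$, and $v_\mu(s)=v_\mu(c_i)$. ∎

## 4. Proof of Theorem A

**Proposition 4.** *For every nonzero $s\in R_{a,m}$ there is $\varepsilon>0$ such that $v_\mu(s)\ge m$ for all $\mu\in(\nu-\varepsilon,\nu)$.*

*Proof.* There is a single pair $(i,j)\in\mathbb N^2$ such that $v_\mu(s)=i+\mu j$ for all $\mu<\nu$ sufficiently close to $\nu$. Apply (∗) with an irrational such $\mu$. We obtain a nonzero section $\sigma$, defined on all of $\Sigma$, of
$$(a\lambda-m\delta_2-iD_1-jD_2)|_\Sigma .$$

A general point of $\Sigma$ is a smooth curve $C'$ of genus $h$ with two elliptic tails. Choose such a point at which $\sigma$ does not vanish. Moving the two attaching points, as in the definition of $Y_0$, gives a morphism $C'\times C'\to\Sigma$ through this point.

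On $C'\times C'$ the bundle $\lambda$ is trivial, because the Jacobian is constant. As in Lemma 2, the classes $\delta_2$, $-D_1$ and $-D_2$ pull back to $\Delta$, $K_1+\Delta$ and $K_2+\Delta$. So $\sigma$ pulls back to a nonzero section of $L(i,j,m)$.

Now apply Lemma 1(a). If $j=0$, then $v_\mu(s)=i\ge m$. If $j>0$, then $i+\nu j>m$, so $i+\mu j>m$ for $\mu$ close to $\nu$. ∎

**Proposition 5.** *For every $\mu\in(0,\nu)$ there are $a,m$ and a nonzero $s\in R_{a,m}$ with $v_\mu(s)<m$.*

*Proof.* Choose positive integers $b,c$ with $\mu b<c<\nu b$. For $N\gg0$ put
$$\mathcal L=\mathcal O_M\big(-ND_1-bD_2-(N+c)D_0\big).$$
By Lemmas 2 and 1(b), $\mathcal L$ is ample on $Y_0$. It is also ample on $Y_1$ and $Y_2$: its degree on the factor $C$ is positive, and its degrees on the elliptic factors are $b+c$ and $2N+c-b$.

It follows that the lifts $Y_i\to F$ contract no curves, so they are finite. Since they cover $F$, the restriction $\mathcal L|_F$ is ample.

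Ampleness on a fibre of a proper morphism is an open condition on the base (EGA III, 4.7.1). So there is a function $w$ on $V$ with $w(o)\ne0$ such that $\mathcal L$ is ample on $U'=t^{-1}(V_w)$. Since $t$ is proper, we may also assume that $U'$ meets no boundary divisor other than $D_0,D_1,D_2$. Then $\delta_2=D_0$ on $U'$. Also $\eta\in U'$, because $\Sigma$ meets $F$.

For some $r>0$ there is a section $f$ of $\mathcal L^r$ over $U'$ that generates $\mathcal L^r$ at $\eta$. Regard $f$ as a function. It vanishes to order at least $r(N+c)$ along $\delta_2$, and at $\eta$ it is a unit times $z_1^{rN}z_2^{rb}$.

After multiplication by a power of $w$, which is a unit at $\eta$, it extends to a section of $\mathcal O(-r(N+c)\delta_2)$ over $U$. It satisfies
$$v_\mu(f)=r(N+\mu b)<r(N+c).$$
Lemma 3 now gives $s$. ∎

*Proof of Theorem A.* Suppose that $R$ is generated by finitely many nonzero bihomogeneous elements $s_k\in R_{a_k,m_k}$. By Proposition 4, there is one $\mu\in(0,\nu)$ with $v_\mu(s_k)\ge m_k$ for all $k$.

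Every element of $R_{a,m}$ is a linear combination of monomials in the $s_k$ of bidegree $(a,m)$. Since $v_\mu$ is a valuation, $v_\mu(s)\ge m$ for all $s\in R_{a,m}$ and all $a,m$. This contradicts Proposition 5.

The same argument applies to every Veronese subring of finite index, since the section in Proposition 5 may be replaced by a power. One such subring is the ring of sections of two line bundles on the coarse space. Hence $\overline M_g$ is not a Mori dream space. ∎

## 5. Proof of Theorem B

From now on the ground field is $\mathbb C$.

**Lemma 6.** *There is a nonzero $u\in R_{a_0,m_0}$, with $m_0>0$, such that $v_\mu(u)\le m_0$ for all $\mu\in(0,\nu)$.*

*Proof.* Let $p\in F$ be the image of a point $(x,y)\in Y_0$ with $x\ne y$. Identify a small analytic neighbourhood $B$ of $o$ with a neighbourhood, in Siegel space, of a block diagonal period matrix of $J(C)\times E_1\times E_2$.

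Choose a member $\omega$ of the normalized basis of differentials on $C$ with $\omega(x)\ne0$. Let $\tau$ be the matrix entry in the row of $\omega$ and the column of $E_1$. For small $B$, the function $\tau\circ t$ vanishes on $D_0\cap t^{-1}(B)$, since the Jacobians there split off a deformation of $J(C)$. So it is a holomorphic section of $\mathcal O(-\delta_2)$ over $t^{-1}(B)$.

Let $q\mapsto\gamma(q)$ be the arc through $p$ obtained by plumbing the node between $C$ and $E_1$ with parameter $q$, keeping the other node. This arc lies in $D_2$. The first-order variation formula for periods at a separating node [Fay, Chapter III; Ya] gives
$$\tau(t(\gamma(q)))=\kappa\,\omega(x)\,q+O(q^2),\qquad\kappa\ne0 .$$

We apply the comparison theorem for proper direct images (SGA 1, XII.4.2) to $t_*\mathcal O(-\delta_2)$ on the affine variety $V$. Near $F$, it expresses $\tau\circ t$ as a combination of elements of $H^0(U,\mathcal O(-\delta_2))$ with holomorphic coefficients. So one such element $f$ vanishes to order at most one along $\gamma$. Hence $f\notin(z_1^2,z_2)$ at $p$.

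Fix an irrational $\mu_0>\nu$. For this weight $\mathcal I_{>1}=(z_1^2,z_2)$, so (∗) gives $v_{\mu_0}(f)\le1$. Lemma 3 yields $u$ with $v_{\mu_0}(u)\le m_0$. Finally, $v_\mu(u)$ is nondecreasing in $\mu$. ∎

*Proof of Theorem B.* Let $N>a_0/m_0$ be an integer. The class $N\lambda-\delta_2$ is the sum of the effective class $(a_0/m_0)\lambda-\delta_2$ and a positive multiple of the big class $\lambda$. So it is big.

Given $\mu\in(0,\nu)$, take $s$ as in Proposition 5. For $r\gg0$, the section $su^r$ lies in some $R_{a,m}$ with $a<Nm$. By Lemma 6 it still satisfies $v_\mu(su^r)<m$. Therefore
$$s'=(su^r)^e\,\phi^{\,Nm-a}\in H^0\big(em(N\lambda-\delta_2)\big),\qquad v_\mu(s')<em .$$
Thus Proposition 5 holds within the section ring of $N\lambda-\delta_2$. The proof of Theorem A shows that this ring is not finitely generated. ∎

## 6. Proof of Theorem C

The space $\overline M_2$ is an image of the log Fano threefold $\overline M_{0,6}$, so it is a Mori dream space [KM, HK, Ok]. By Theorem A, it remains to treat $X=\overline M_3$. Divisors in this section have rational coefficients, and $\sim$ denotes $\mathbb Q$-linear equivalence.

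### 6.1 Known facts

The classes $\lambda,\delta_0,\delta_1$ form a basis of $\operatorname{Pic}(X)_{\mathbb Q}=N^1(X)_{\mathbb Q}$. On the coarse space, the boundary divisors and the hyperelliptic divisor have classes
$$\Delta_0=\delta_0,\qquad\Delta_1=2\delta_1,\qquad H=18\lambda-2\delta_0-6\delta_1 .$$
The canonical class of the stack is $13\lambda-2\delta_0-2\delta_1=K_X+\frac12H+\frac12\Delta_1$. Hence $K_X=4\lambda-\delta_0$. For these formulas see [HM, ACG].

Put
$$P=12\lambda-\delta_0,\qquad Q=10\lambda-\delta_0-2\delta_1,$$
$$G=28\lambda-3\delta_0-8\delta_1,\qquad S=21\lambda-2\delta_0-6\delta_1 .$$
Then
$$G=Q+H,\qquad S=3\lambda+H=\tfrac34G+\tfrac14\Delta_0. \tag{1}$$
The class $\lambda$ is big and semiample. The classes $P$ and $Q$ are nef [Fa].

The basepoint-free theorem shows that $P$ and $Q$ are semiample. For $P$, the variety $X$ is klt and $P-K_X=8\lambda$ is nef and big. The class $Q=\lambda+\frac12H+\frac12\Delta_1$ is nef and big, and
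$$\tfrac{13}{10}Q=K_X+\tfrac12H+\tfrac7{10}\Delta_0+\tfrac15\Delta_1 .$$
The pair on the right is klt, because its log pullback to the smooth stack has normal crossing boundary $\frac7{10}\delta_0-\frac35\delta_1$.

There is a finite surjection $\widetilde H=\overline M_{0,8}/S_8\to H$. The three boundary classes $\xi_0,\xi_1,\delta_1$ of $\widetilde H$ are linearly independent and generate its effective cone [KM, Theorem 1.3(1)]. With the normalization of Cornalba and Harris [CH], we have $\delta_0=\xi_0+2\xi_1$ and $28\lambda=3\xi_0+8\xi_1+8\delta_1$ on $\widetilde H$. Hence
$$28\,(a\lambda-b_0\delta_0-b_1\delta_1)|_{\widetilde H}=(3a-28b_0)\xi_0+(8a-56b_0)\xi_1+(8a-28b_1)\delta_1. \tag{2}$$
In particular, $G|_{\widetilde H}=2\xi_1$.

Let $\Xi\subset X$ be the image of $\xi_1$. It is the image of the map $\overline M_{1,2}\times\overline M_{1,2}\to X$ that glues two genus one curves at two points. On each factor, $Q$ pulls back to
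$$10\lambda-\delta_{\rm irr}+\psi_1+\psi_2-2\delta_{0,\{1,2\}} .$$
This is zero, since $\delta_{\rm irr}=12\lambda$ and $\psi_i=\lambda+\delta_{0,\{1,2\}}$. The morphism defined by $\lambda$ remembers only the two $j$-invariants. Therefore
$$\text{the morphism defined by }\lambda+Q\text{ maps }\Xi\text{ to a set of dimension at most }2. \tag{3}$$

### 6.2 Three cones

**Lemma 7.** *The class of every prime divisor $D\ne H,\Delta_0,\Delta_1$ lies in one of the cones $\langle\lambda,P,Q\rangle$, $\langle\lambda,Q,G\rangle$, $\langle\lambda,G,S\rangle$.*

*Proof.* Write $D=a\lambda-b_0\delta_0-b_1\delta_1$. Formula (2) gives $2a\ge7b_1$.

Two families of curves cover $\Delta_1$. Moving the node on the genus two component gives degrees $(\lambda,\delta_0,\delta_1)=(0,0,-2)$. Varying the elliptic tail in a pencil of cubics gives $(1,12,-1)$. Hence $b_1\ge0$ and $a-12b_0+b_1\ge0$.

Let $C$ be a general curve of genus two. Gluing two points of $C$ gives a map $C\times C\to\Delta_0$. The divisor $D$ pulls back to an effective divisor of class $b_0(K_1+K_2+2\Delta)-b_1\Delta$.

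Let $\Theta$ be the sum of the graph of the hyperelliptic involution and one fibre of each projection. It has degree zero on the graph and positive degree on the fibres, so it is nef. We have $\Theta\cdot K_i=4$ and $\Theta\cdot\Delta=8$. Intersecting with $\Theta$ gives $3b_0\ge b_1$.

These four inequalities define the cone spanned by $\lambda,P,G,S$. Indeed, they force $b_0\ge0$, and $b_0=0$ gives the ray of $\lambda$. For $b_0=1$ they read
$$0\le b_1\le3,\qquad a\ge\max\big(12-b_1,\ \tfrac72b_1\big),$$
with vertices $P$, $G/3$ and $S/2$. Since $4Q=P+G$, this cone is the union of the three stated cones. ∎

**Lemma 8.** *There is an effective divisor $T\sim G$ whose support meets $H$ exactly in $\Xi$.*

*Proof.* Fix a smooth genus two curve $C$ and a non-Weierstrass point $p\in C$. The system $|K_C+2p|$ maps $C$ onto a plane quartic with one ordinary cusp. This quartic and the double of a smooth conic are both GIT-semistable [MFK, Chapter 4, §2]. Choose a homogeneous invariant $I$ of ternary quartics, of positive degree, that vanishes at neither.

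Let $T_0\subset X$ be the closure of the locus of smooth quartics with $I=0$. It is a nonzero divisor. Otherwise $I$ would be a scalar multiple of a power of the irreducible discriminant, which vanishes at the double conic.

We claim that $T_0$ contains no curve $X_0$ of either of the following types:

1. a hyperelliptic curve $y^2=f_8(x)$ that is smooth or has one node;
2. a curve $C\cup_pE$, where $E$ is an elliptic tail, possibly nodal.

Suppose it does. Take a stable family over $\mathbb C[[q]]$ with special fibre $X_0$, whose generic fibre is a smooth quartic with $I=0$.

In case 1, consider the relative dualizing sheaf $\omega$. In case 2, the total space has local equation $xy=q^k$ at $p$, and we consider the line bundle $\omega(kE)$. The latter restricts to $K_C+2p$ on $C$ and is trivial on $E$.

In both cases the bundle is globally generated on $X_0$ with $h^0=3$. So its sections extend and define a morphism from the family to $\mathbb P^2$. The limit quartic is the pushforward of the cycle $X_0$. This is a double smooth conic in case 1, and the chosen cuspidal quartic in case 2. The invariant $I$ vanishes on the limit, contrary to its choice. This proves the claim.

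Write $T_0=a\lambda-b_0\delta_0-b_1\delta_1$. By case 1, $T_0|_{\widetilde H}$ is supported on $\xi_1\cup\delta_1$, so (2) gives $3a=28b_0$. By case 2, $T_0$ misses a pencil of elliptic tails, so $a-12b_0+b_1=0$.

Thus the class of $T_0$ is a multiple of $G$. The multiple is positive because $G$ is big. Rescale $T_0$ to obtain $T\sim G$. Then $T|_{\widetilde H}$ is supported on the boundary and has class $2\xi_1$. By linear independence of the boundary classes, its support is $\xi_1$. ∎

### 6.3 Finite generation on each cone

The next lemma concerns two effective divisors whose difference is pulled back from the base of a contraction, as in the proof of [KM, 2.5]. We omit pullback symbols.

**Lemma 9.** *Let $W\to Z$ be a birational morphism of normal projective varieties. Let $A_1,A_2$ be semiample on $Z$, and let $B_1,B_2$ be effective $\mathbb Q$-Cartier divisors on $W$ with*
$$L\sim A_1+B_1\sim A_2+B_2 .$$
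*Then there are a birational morphism $W'\to W$, a factorization $W'\to Z'\to Z$ with $W'$ and $Z'$ normal and projective, and an effective $\mathbb Q$-Cartier divisor $\mathcal E$ on $W'$, such that:*

(i) *$B_1-\mathcal E$ and $B_2-\mathcal E$ are effective with disjoint supports; in particular $\mathcal E$ lies over $B_1\cap B_2$;*

(ii) *$L-\mathcal E$ is the pullback of a semiample class on $Z'$;*

(iii) *the fibres of $Z'\to Z$ have dimension at most one.*

*Proof.* After scaling, we may assume that all divisors are Cartier, the equivalences are linear equivalences, and the $A_i$ are globally generated. Let $W'$ be the normalized blow-up of the ideal $\mathcal O(-B_1)+\mathcal O(-B_2)$. Let $\mathcal O(-\mathcal E)$ be the inverse image of this ideal. This gives (i).

The two disjoint divisors define a surjection $\mathcal O(A_1)\oplus\mathcal O(A_2)\to\mathcal O(L-\mathcal E)$ on $W'$. It defines a morphism from $W'$ to the $\mathbb P^1$-bundle $\mathbb P_Z(\mathcal O(A_1)\oplus\mathcal O(A_2))$. Under this morphism, the globally generated bundle $\mathcal O(1)$ pulls back to $L-\mathcal E$. Take $Z'$ to be the Stein factorization. ∎

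We also use the following standard fact. Let $W\to Z$ be a birational morphism of normal projective varieties. Adding to a pulled-back divisor an effective divisor whose image has codimension at least two does not change the space of sections.

**Proposition 10.** *The rings $R(\lambda,Q,G)$ and $R(\lambda,G,S)$ on $X$ are finitely generated.*

*Proof.* **The first ring.** Let $X\to Z_0$ be the birational contraction defined by $\lambda+Q$. Both $\lambda$ and $Q$ descend to semiample classes on $Z_0$. Apply Lemma 9 to
$$G\sim0+T\sim Q+H .$$
We obtain $W_1\to Z_1\to Z_0$ and a divisor $\mathcal E_1$ lying over $\Xi$. The class $G'=G-\mathcal E_1$ comes from a semiample class on $Z_1$.

By (3) and (iii), the image of $\mathcal E_1$ in the sixfold $Z_1$ has dimension at most $3$. So, up to Veronese subrings, $R(\lambda,Q,G)$ equals the ring $R(\lambda,Q,G')$ of three semiample classes on $Z_1$. It is therefore finitely generated.

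**The second ring.** Put $H'=H-\mathcal E_1$ on $W_1$. This divisor is effective and disjoint from $T-\mathcal E_1\sim G'$. So a multiple of $G'$ is trivial on its support.

Let $W_1\to\overline Z$ be the birational contraction defined by $\lambda+G'$. It factors through $Z_1$, and both $\lambda$ and $G'$ descend to semiample classes on $\overline Z$. By (1),
$$S-\tfrac34\mathcal E_1\ \sim\ 3\lambda+\big(H'+\tfrac14\mathcal E_1\big)\ \sim\ \tfrac34G'+\tfrac14\Delta_0 , \tag{4}$$
where $\Delta_0$ denotes the total pullback.

The two effective divisors in (4) meet inside $\mathcal E_1\cup(H'\cap\Delta_0)$. The image of this set in $\overline Z$ has dimension at most $3$. For $\mathcal E_1$ this follows from the first part. On $H'\cap\Delta_0$ the class $G'$ is trivial, and $\lambda$ maps $\Delta_0$ into the three-dimensional boundary of $A_3^*$.

Apply Lemma 9 to (4). We obtain $W_2\to Z_2\to\overline Z$ and a divisor $\mathcal E_2$ with
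$$G=G'+\mathcal E_1,\qquad S=S'+\tfrac34\mathcal E_1+\mathcal E_2 ,$$
where $\lambda,G',S'$ come from semiample classes on $Z_2$. By (iii), the images of $\mathcal E_1$ and $\mathcal E_2$ in the sixfold $Z_2$ have dimension at most $4$. So, up to Veronese subrings, $R(\lambda,G,S)$ equals $R(\lambda,G',S')$, which is finitely generated. ∎

*Proof of Theorem C.* The classes of $H,\Delta_0,\Delta_1$ form a basis of $\operatorname{Pic}(X)_{\mathbb Q}$. Grade the Cox ring by the lattice they span.

By Lemma 7, every homogeneous section is a monomial in the canonical sections of these three divisors, times a section whose degree lies in the convex cone $\langle\lambda,P,G,S\rangle$. That cone is the union of the three cones of Lemma 7.

The subring graded by $\langle\lambda,P,Q\rangle$ is finitely generated, because these classes are semiample. The subrings graded by the other two cones are finitely generated by Proposition 10. Generators of these three subrings, together with the three canonical sections, generate the Cox ring. So $\overline M_3$ is a Mori dream space. ∎
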